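\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}\newcommand{\EE}{\mathbf E}
\newcommand{\F}{\mathcal F}\newcommand{\W}{\mathcal W}\newcommand{\M}{\mathcal M}
\newcommand{\FPS}{\mathbb A}\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf 1}\DeclareMathOperator{\dist}{dist}
\newtheorem{theo}{Theorem}[section]\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}\newtheorem{df}[theo]{Definition}
\numberwithin{equation}{section}
\title{Conformal invariance for the percolation of\\ Brownian late points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Divide the plane into cells of diameter $r$, and call a cell white if a Wiener sausage of radius~$\eps$ has not yet covered it. For $r=\eps^{1-\sqrt\alpha}$, $0<\alpha<1$, the white cells stop percolating at about $\alpha$ times the cover time. We prove that this phase transition has a conformally invariant scaling limit. In the critical window the covered clusters converge to first passage sets of the Gaussian free field, whose boundaries are of SLE$_4$ type. On the torus, the time at which a rectangle is first crossed by covered cells has a limit law. The limits are universal: they are the same for a general class of increasing local functions of the occupation measure, including its level sets.
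\\[.3cm]\textbf{Keywords:} Wiener sausage, late points, vacant set, percolation, Gaussian free field, conformal invariance.
\\[.3cm]\textbf{AMS 2020 subject classifications:} Primary: 60J65, 60K35; Secondary: 60G60, 60J67.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Random interlacements were introduced in~\cite{Sz} to study the connectivity of the set that a random walk leaves unvisited. In dimension $d\ge3$ this set has a sharp percolation transition~\cite{DGRST}. In the plane, the interlacements of Comets, Popov and Vachkovskaia~\cite{CPV}, and their Brownian version constructed by Comets and Popov~\cite{CP}, describe the unvisited set as seen from one late point.

Much is known about the number and the location of planar late points. Their clustering exponents were found in~\cite{DPRZ}, and in wired domains their spatial distribution is a Liouville measure~\cite{AB}. The cover time of the sphere is tight~\cite{BRZ}, and limit laws have recently been obtained for wired domains~\cite{LS} and for the torus~\cite{DRZ,Zh}. These results do not say how the late points are \emph{connected}.

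In this paper we look at the uncovered set at the resolution at which it percolates, and we determine its critical scaling limit. The limit is not that of ordinary percolation. It is given by the first passage sets of the Gaussian free field (GFF), constructed by Aru, Lupu and Sep\'ulveda~\cite{ALS1}.

At a fixed scale the occupation measure is close to a GFF by the central limit theorem. This does not settle the question. Being covered is an extremal event at a vanishing scale, crossings are not continuous functions of the field, and the Gaussian approximation deteriorates as one descends through the scales. Even the width of the critical window is not clear in advance.

The closest earlier results concern fields with a Markov property. Schramm and Sheffield~\cite{SS1,SS2} proved that contour lines of the discrete GFF converge to SLE$_4$, and Miller~\cite{Mi} extended this to convex gradient models. Level sets of the metric graph GFF converge to first passage sets~\cite{ALS2}. Crossing estimates for the GFF and for occupation fields of loop soups are in~\cite{DWW,GNQ}. We know of no earlier scaling limit for the percolation of the vacant set, or of the local time, of planar Brownian motion.

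The proof has three parts. First, any limit of the colouring is local and monotone with respect to the limiting GFF. Here we exchange the tails of two paths at an intersection point, as in the rewiring of loop soups~\cite{We}, and use a total variation estimate in the spirit of~\cite{BGP}. Second, a local monotone colouring whose critical window is bounded at all scales has a deterministic boundary value along its clusters. This is an analogue of the height gap lemma of~\cite{SS1}, whose idea of forgetting the surroundings we borrow; the exploration martingale we use appears in~\cite{DL}. Third, the resulting limit has a window of \emph{universal} width, so that an induction on scales shows that the window never grows.

\section{Formal definitions and results}

We write $B(x,\rho)$ for a disc, $\lambda B$ for the concentric dilate of a disc~$B$, and $D=B(0,1)$. The letters $C,c$ denote positive constants. The GFF $\Phi$ in~$D$ has zero boundary values and covariance $-\ln|x-y|+O(1)$. Its circle averages are $\Phi_\rho(x)$, and $(f,g)_\nabla=\frac1{2\pi}\int\nabla f\cdot\nabla g$.

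\subsection{Clouds and colouring rules}

Let $\nu_B$ be the Brownian excursion measure in a disc~$B$, normalized to have occupation density~$1$, and let $\nu=\nu_D$. The \emph{cloud in $B$ at height $X$} is the Poisson process of intensity $u\nu_B$, where $u=X^2/2\pi$. It is the Brownian interlacement of the disc, and it is scale invariant. If $\ell$ is its occupation measure, then $\pi(\ell-u)/X$ has exactly the covariance of the GFF, and converges to it as $X\to\infty$.

Tile the plane by regular hexagons (\emph{cells}) of diameter~$r$, one of them centred at~$0$. A \emph{rule of mesh $r$} colours the cell with centre~$x$ black or white according to the restriction of $\ell$ to $B(x,r)$. The rule is the same for all cells, and increasing~$\ell$ can only turn white into black. A black path is a path in the interior of the union of the black cells, and likewise for white.

\begin{df}
Consider a sequence of rules with meshes $r_n\to0$. Let $p_n(X)$ be the probability that the cell at~$0$ is black for the cloud in $B(0,2r_n)$ at height~$X$. The sequence is \emph{admissible} if there are numbers $m_n\ge c\ln(1/r_n)$ such that
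\[
\lim_{t\to\infty}\liminf_{n\to\infty}\big(p_n(m_n+t)-p_n(m_n-t)\big)=1 .
\]
\end{df}

\begin{prop}\label{p_ex}
The following rules are admissible when $r_n\to0$.
\begin{itemize}
\item[(i)] A cell is black if it is contained in the $\eps_n$-neighbourhood of the paths, where $r_n\ge\eps_n^{\varkappa}$ for some $\varkappa<1$. Here $m_n=2\ln(r_n/\eps_n)-\frac12\ln\ln(r_n/\eps_n)$.
\item[(ii)] A cell is black if its mean occupation density is at least $\lambda_n\ge c\ln^2r_n$. Here $m_n=\sqrt{2\pi\lambda_n}$.
\end{itemize}
\end{prop}

\subsection{First passage sets}

Recall from~\cite{SS2} that a random closed set $A$ is \emph{local} if, given $A$ and the field on~$A$, the field off $A$ is a harmonic function $H$ plus a zero-boundary GFF. Write $\F_A$ for the conditioning $\sigma$-field. We use the following result of~\cite[Section~4]{ALS1}. For $a>0$ there is an a.s.\ unique local set $\FPS_{-a}$ which is connected, contains $\partial D$, has $H\equiv-a$, and is such that $\EE[\Phi\mid\F_A]+a$ is a nonnegative measure. It is a function of $\Phi$, it is conformally invariant in law, and it is built from SLE$_4$-type level lines.

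\subsection{Main results}

Fix an admissible sequence. For the cloud in~$D$, let $A_{n,\delta}$ be the union of the collar $\{1-\delta\le|x|\le1\}$ and of all black paths that meet it. Let $\Phi_n=\pi(\ell-u)/X$. Sets converge in the Hausdorff sense, and fields in $H^{-1}(D)$.

\begin{theo}\label{t_disc}
There are heights $X_n^c\sim m_n$ with the following property. For every $a>0$, at height $X_n^c+a$ the pair $(\Phi_n,A_{n,\delta})$ converges in law to $(\Phi,\FPS_{-a})$, as $n\to\infty$ and then $\delta\to0$.
\end{theo}

For instance, by~\cite{ALS1}, the limiting hole around $0$ has conformal radius at most $e^{-t}$ with probability $\operatorname{erf}(a/\sqrt{2t})$.

Now apply the rules to one Brownian motion on the torus of unit area, inside a fixed embedded disc. Let $(R_\theta)$ be a family of rectangles in a compact part of this disc, which become strictly longer and strictly thinner as $\theta$ increases. Let $\vartheta_n(R)$ be the first time at which a black path crosses $R$ lengthwise. By duality, this is when the white cells cease to cross $R$ in the other direction. Let $\Phi^{\mathbb T}$ be the zero-mean GFF on the torus.

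\begin{theo}\label{t_torus}
For all but countably many $\theta$, with $R=R_\theta$,
\[
\sqrt{2\pi\vartheta_n(R)}-X_n^c\ \longrightarrow\ T_R(\Phi^{\mathbb T})\quad\text{in law}.
\]
The functional $T_R$ and the exceptional set do not depend on the rule. The variable $T_R(\varphi)$ is the least $t$ for which $\varphi+t$ has a first passage crossing of~$R$, as defined in Lemma~\ref{l_rect}.
\end{theo}

Take rule~(i) with $r=\eps^{1-\sqrt\alpha}$. The critical time is then asymptotic to $\frac{2\alpha}\pi\ln^2\eps$, which is the time scale of $\mathrm{BRI}(\alpha)$ in~\cite{CP}. The critical window has width of order $\ln(1/\eps)$.

The bound $m_n\ge c\ln(1/r_n)$ serves only to keep the critical height large at all intermediate scales. We do not treat $r$ comparable to~$\eps$, and we do not prove convergence of interfaces as curves.

\section{Some auxiliary facts}

\subsection{Limit systems}

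Let $X_n\to\infty$ and $u_n=X_n^2/2\pi$, and take rules whose meshes converge to some $r\ge0$. The case $r>0$ occurs when a microscopic disc is blown up to~$D$.

An \emph{observable} is an increasing function of the colouring, with values in $\{0,1\}$ or in the closed sets, which depends only on the cells meeting a fixed compact subset of~$D$. Its \emph{support} is the $2r$-neighbourhood of that subset. Examples are the indicator of a black circuit, a black cluster after some region has been repainted, and the squares of a grid met by such a cluster.

We need only countably many observables. Pass to a subsequence along which they converge jointly with~$\Phi_n$, and call the limit law $\PP$ a \emph{system}. Geometric relations between observables hold for each~$n$ and pass to the limit, and it is in this sense that we speak of paths in a system. For closed~$V$, let $\F(V)$ be generated by $\Phi|_V$ and the observables supported in~$V$. For $f\in C_c^\infty(D)$, let $\PP_f$ have density $\exp((\Phi,f)_\nabla-\frac12\|f\|_\nabla^2)$, so that the field is shifted by~$f$.

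For $F\in L^2(\nu)$ put $\W_n(F)=u_n^{-1/2}(\sum_wF(w)-u_n\int F\,d\nu)$, the sum being over the cloud~$\omega$. These variables converge to an isonormal process~$\W$. With $I_v(w)=\int\nabla v(w_t)\cdot dw_t$, $v\in H^1_0(D)$, we have $(\Phi,v)_\nabla=\W(I_v)/\sqrt{2\pi}$.

\begin{lem}\label{l_swap}
Let $G_n$ be uniformly bounded functions of $\ell|_V$, with $V\subset D$ compact, and suppose $(\W_n,G_n)\to(\W,G)$ in law. Then $\EE[G\mid\W]=\varphi(\Phi|_V)$ for some $\varphi$. If the $G_n$ are increasing, then $\varphi(\Phi+f)\ge\varphi(\Phi)$ a.s.\ for each nonnegative $f\in C_c^\infty(D)$.
\end{lem}

\begin{proof}
Let $\chi$ be a trigonometric polynomial in finitely many $\W(F')$, with each $F'$ bounded and supported on a set of finite measure. Let $\chi_n$ be the same function of $\W_n$, and set
\[
g_n(w)=\sqrt{u_n}\,\EE\big[\chi_n(\omega)\big(G_n(\omega+\delta_w)-G_n(\omega)\big)\big].
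\]
For bounded $\Gamma$, the Poisson chaos expansion~\cite[Ch.~18]{LP} gives
\[
\EE\Gamma(\omega+\delta_w+\delta_{w'})=k_0+k_1(w)+k_1(w')+k_2(w,w'),
\]
where $k_0+k_1(w)=\EE\Gamma(\omega+\delta_w)$ and $u_n\|k_1\|^2+\frac12u_n^2\|k_2\|^2\le\operatorname{Var}\Gamma$. Apply this to $e^{i\W_n(F')}G_n$, noting that adding $w$ multiplies the exponential by $e^{iF'(w)/\sqrt{u_n}}$. We find that $g_n$ is bounded in $L^2(\nu)$. Also, in $L^2$ of sets of finite measure,
\begin{equation}\label{e_two}
\EE[\chi_n(\omega)G_n(\omega+\delta_w+\delta_{w'})]=\EE[\chi_nG_n]+\frac{g_n(w)+g_n(w')}{\sqrt{u_n}}+O(u_n^{-1}).
\end{equation}
Let $g$ be a weak limit of $g_n$. It is a function of the occupation measure of $w$ in~$V$, and vanishes if $w$ avoids~$V$. Mecke's formula gives
\begin{equation}\label{e_ibp}
\EE\big[G\,(\chi\W(F)-\partial_F\chi)\big]=\textstyle\int gF\,d\nu,\qquad F\in L^2(\nu).
\end{equation}

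We claim that $g=I_v$ for some $v$. Weight $\nu\otimes\nu$ by the intersection local time of $w,w'$ in a compact set; this weight is square integrable. Under the weighted measure the intersection point $z$ is uniform, and the four paths leaving it are independent Brownian motions $p_1,\dots,p_4$ (see~\cite{LG}). The left side of~\eqref{e_two} does not depend on how these four paths are paired. Hence
\[
g(p_1,p_2)+g(p_3,p_4)=g(p_1,p_4)+g(p_3,p_2).
\]
Integrating out $p_3,p_4$, we see that for a.e.\ $s$ the variable $g(w)$ is the sum of a function of the past and a function of the future of $w$ at time~$s$.

Write $g=\int K_t\cdot dw_t$ by It\^o's representation. There is no initial term, because an excursion at distance $\delta$ from $\partial D$ goes on to hit $V$ with probability $O(\delta)$. By the decomposition above, $K_t$ is a function of $w|_{[s,t]}$ for a.e.\ $s<t$. Blumenthal's law for the reversed path gives $K_t=K(w_t)$, with $K\in L^2(D;\R^2)$. The integral of a divergence-free field is odd under time reversal, while $g$ and all $I_v$ are even. So $K=\nabla v$ with $v\in H_0^1(D)$.

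Resampling, given its endpoints, a piece of $w$ inside a disc disjoint from $V$ does not change~$g$. The integral over that piece is then a function of its endpoints, so $v$ is harmonic off~$V$. By~\eqref{e_ibp}, $\EE[G\mid\W]$ has zero weak derivative in every direction orthogonal to all such~$I_v$. This proves the first assertion.

If $G_n$ is increasing and $\chi\ge0$, then $g\ge0$. For $\psi^2=1+tf$, let $\nu^\psi$ be the excursion measure of the diffusion with drift $\nabla\psi/\psi$. It is absolutely continuous with respect to~$\nu$, and its occupation density is~$\psi^2$. Thus
\[
0\le\textstyle\int g\,d\nu^\psi=\int g\,d\nu+\frac t2\int\nabla v\cdot\nabla f .
\]
Letting $t\to\infty$ gives $\int gI_f\,d\nu\ge0$. By~\eqref{e_ibp}, the weak derivative of $\varphi$ in the direction $f$ is nonnegative.
\end{proof}

Next, fix concentric discs $V\Subset V'\Subset V''$. A \emph{piece} of a path runs from a visit to $\partial V'$ until the next exit from~$V''$. Its \emph{core} is the part between its first and last visits to $\overline V$, or $\varnothing$ if there are none. Let $p_e$ be the law of the core given the pair $e$ of endpoints of the piece, and fix one of these laws, $p$. The densities $dp_e/dp$ are ratios of Poisson kernels; they are uniformly smooth and bounded above and below. For an array $\mathbf e=(e_j)$ let $p_{\mathbf e}=\sum_jp_{e_j}$, and let $\Pi_{\mathbf e}$ be the law of the occupation measure in $V$ of independent pieces with these endpoints.

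\begin{lem}\label{l_pieces}
Suppose that the counting measures of $\mathbf e_n$ and $\mathbf e_n'$, divided by $u_n$, have the same nonzero limit. Then
\[
\|\Pi_{\mathbf e_n}-\Pi_{\mathbf e_n'}\|_{TV}\le Cu_n^{-1/2}\|p_{\mathbf e_n}-p_{\mathbf e_n'}\|_{L^2(p)}+o(1).
\]
If $p_{\mathbf e_n'}\ge p_{\mathbf e_n}$, then $\Pi_{\mathbf e_n'}G_n\ge\Pi_{\mathbf e_n}G_n-o(1)$ for increasing $G_n$ with values in $[0,1]$.
\end{lem}

\begin{proof}
Pad the shorter array with laws $\delta_\varnothing$. Match the two lists of laws $p_j,p_j'$ so that $q_j=p_j'-p_j$ satisfies $\sum\|q_j\|=o(u_n)$. Let the cores $\xi_j$ have laws $p_j+tq_j$. Each unpadded law is at least $cp$, so a binomial number $M$ of the cores, of order $u_n$, may be taken i.i.d.\ with law~$p$.

Let $G$ be a symmetric function of the cores with $|G|\le1$, and let $q,q'$ be signed measures of mass zero. Symmetrizing over the i.i.d.\ cores and using Cauchy--Schwarz,
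\[
\Big|\EE\!\int\! G(\dots,\xi)\,q(d\xi)\Big|\le\frac{C\|q\|}{\sqrt{u_n}},\qquad
\Big|\EE\!\iint\! G(\dots,\xi,\xi')\,q(d\xi)q'(d\xi')\Big|\le\frac{C\|q\|\|q'\|}{u_n}.
\]
Now $\frac d{dt}\EE G=\sum_j\EE\int G((\xi_i)_{i\ne j},\xi)q_j(d\xi)$. Restoring $\xi_j$ in the $j$th term costs $C\|q_j\|/u_n$, by the second bound with $q'=p_j+tq_j-\delta_\varnothing$. So the derivative is $\EE\int G((\xi_i)_i,\xi)(\sum_jq_j)(d\xi)+o(1)$. Both assertions follow.
\end{proof}

\begin{prop}\label{p_LM}
Every system has the following properties.
\begin{itemize}
\item[(L)] Given $\Phi$, the law of the observables supported in $V$ is a kernel $\kappa(\Phi|_V)$. Let $B\Subset D$ be a disc. Given $\F(D\setminus B)$, the field in $B$ is a harmonic function $h_B$ plus a GFF in~$B$, and the observables supported in $B$ are given by the same kernel. We denote this law by $\PP^B_{h_B}$.
\item[(M)] For $f\ge0$, the laws $\PP_g$ and $\PP_{g+f}$ can be coupled so that the fields differ by~$f$, all observables are ordered, and those supported off $\operatorname{supp}f$ are equal.
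\end{itemize}
For constant $t$, $\PP^B_t$ is the limit law of the cloud in $B$ at height $X_n+t$. More generally, consider any ensemble of paths whose pieces are conditionally independent given the rest, whose endpoints obey the same law of large numbers as for the cloud, and for which $\M_n=u_n^{-1/2}(p_{\mathbf e_n}-u_n\bar p)$ is tight in $L^2(p)$. Here $u_n\bar p$ is the mean of $p_{\mathbf e_n}$ for the cloud. Then any limit has kernel $\kappa$ in~$V$, and its field in $V$ is absolutely continuous with respect to~$\Phi|_V$.
\end{prop}

\begin{proof}
The first sentence of (L) is Lemma~\ref{l_swap}. That lemma and Strassen's theorem give the ordered coupling in~(M). Ordered variables with equal laws are equal, which completes~(M).

The mean measure of the endpoints is determined by the occupation density, so it is the same for the cloud in any disc containing $V''$. For the cloud in $D$, $\M_n$ converges to a Gaussian $\M$. Its support is the closed span $\mathcal H$ of the $p_e$, since an excursion may have exactly one piece, with arbitrary endpoints. By Lemma~\ref{l_pieces}, along a subsequence, the conditional law of the field and the observables in $V$, given everything but the pieces, converges to a law $\Pi_\M$. The map $m\mapsto\Pi_m$ is Lipschitz in total variation on~$\mathcal H$, and is the same for all the ensembles considered.

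As $\M$ is a function of $\W$, Lemma~\ref{l_swap} shows that for a.e.\ $m$ the law $\Pi_m$ has kernel $\kappa$ and an absolutely continuous field. By continuity this holds for all $m\in\mathcal H$. Finally, the first sentence of (L) shows that $\F(D\setminus B)$ is independent of the zero-boundary GFF in~$B$. The remaining assertions follow.
\end{proof}

Let us record three consequences. Replacing $X_n$ by $X_n+t$ replaces $\kappa(\Phi)$ by $\kappa(\Phi+t)$; we call this \emph{recentring}. A cluster, enlarged by $2r$, is a local set by~(L) and~\cite[Lemma~3.9]{SS2}, and we may include in $\F_A$ any observable determined by the colours near it. Lastly, (L) and (M) are symmetric under exchanging the colours and the sign of~$\Phi$.

\subsection{Windows}

A \emph{circuit of $B$} is a circuit in $\frac12B\setminus\frac14B$ surrounding the centre. Before passing to the limit, discs are centred at the nearest centre of a cell. Let $\eta_0$ be a small absolute constant.

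\begin{df}
The interval $[\mu-W,\mu+W]$ is a \emph{window at scale} $\rho\ge1000r$ if, for every disc $B$ of radius $\rho$, a black circuit of $B$ has $\PP^B_{\mu+W}$-probability at least $1-\eta_0$, and a white circuit of $B$ has $\PP^B_{\mu-W}$-probability at least $1-\eta_0$.
\end{df}

Fix such a window. Constants may depend on $W$, but not on $\mu$ or~$\rho$. For a disc $B$ of radius $R\rho$, $R\ge8$, and $t\ge W$, we have
\begin{equation}\label{e_P}
\PP^B_{\mu+t}\big[\text{white path of diameter}\ge L\rho\text{ in }\tfrac34B\big]\le CR^2\big(e^{-L}+e^{-c(t-W)^2/\ln R}\big),
\end{equation}
with absolute constants, and symmetrically for black. To see this, take the discs $B'$ of radius $\rho$ centred on a grid of mesh $\rho/10$. The second term bounds the probability that $h_{B'}<\mu+W$ somewhere in some $\frac34B'$. By (L) and (M), the probability that $j$ given disjoint discs all satisfy the opposite inequality and have no black circuit is at most $\eta_0^j$. A Peierls argument gives the first term.

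In particular, any two windows at the same scale are within a bounded distance of each other. Otherwise~\eqref{e_P} would exclude long paths of both colours at once.

Write $B_k=B_k(x)=B(x,2^k\rho)$ and $h_k=h_{B_k}-\mu$. By~\eqref{e_P}, $[\mu-W-Ck,\mu+W+Ck]$ is a window at scale $2^k\rho$ for $k\ge k_0$. Apply~\eqref{e_P} once more, from this intermediate window, with $R$ of order $\min(2^k,t^2)$. For $k\ge k_0$ and $t\ge k^2$ we get
\begin{equation}\label{e_circ}
\PP^{B_k}_{\mu+t/2}[\text{no black circuit of }B_k]\le\epsilon(k,t):=Ce^{-\min(c2^k,\,t^{7/4})}.
\end{equation}

Below, $k_*$ is the last index for which $B_k$ stays in a fixed compact set, and weights with larger indices are constants.

\begin{lem}\label{l_tail}
Let $Z_k\le Z_{k+1}\le\cdots$, with $Z_i$ measurable for $\F(D\setminus B_i)$. Suppose that $0\le Z\le Z_k$, and that $Z=0$ whenever $B_k$ has a white circuit. For $k_0\le k\le k_*$ and $t\ge k^2$,
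\[
\EE\Big[Z;\ \inf_{\frac34B_k}h_k<-t\Big]\le\epsilon(k,t)\,\EE Z_k+C\sum_{i\ge k}e^{-ct^22^{i-k}}\EE Z_{i+1}.
\]
The symmetric bound holds for black circuits and $\sup h_k>t$.
\end{lem}

\begin{proof}
If $h_k\le-t/2$ on $\frac34B_k$, use~\eqref{e_circ}. Otherwise the oscillation of $h_k$ there exceeds~$t/2$. Let $O_i$ be the oscillation of $h_i-h_{i+1}$ on $\frac34B_i$, with $h_{k_*+1}=0$. It is uniformly sub-Gaussian and independent of $Z_{i+1}$. The oscillation of $h_k$ is at most $C\sum_{i\ge k}2^{k-i}O_i$, so $O_i>ct(3/2)^{i-k}$ for some~$i$.
\end{proof}

\subsection{Estimates under harmonic measure}

Fix concentric discs $U''\Subset U'\Subset U\Subset D$ and $z\in U''$. Let $A$ be the union of the \emph{source} $\overline D\setminus U$ and all black paths meeting it, and let $H$ be its harmonic function. Write $A^{-B}$ and $A^{+B}$ for this set when $B$ is repainted white, respectively black. If $r>0$, we enlarge $A$ and the repainted discs by~$2r$.

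Let $Y$ be an independent Brownian motion from $z$, with law $P_z$. Let $\tau$ be its hitting time of $A$, and $\tau_\rho$ the first time it is within $\rho$ of~$A$. Let $\sigma$ be its exit time from a concentric disc whose radius is uniform between those of $U''$ and~$U'$.

Each time $Y$ is within $\varrho$ of $A$, it has probability at least $c$ of hitting $A$ before moving a distance~$10\varrho$. Therefore:
\begin{itemize}
\item[(E)] The part of $Y[0,\tau]$ within $\varrho$ of $A$ is covered by a random number of discs of radius $10\varrho$, and this number has a uniform exponential tail.
\end{itemize}
It follows that $\sigma<\tau$ and $\dist(Y_\sigma,A)\le2^{-j}$ has conditional probability at most $C2^{-j}$ given~$A$. At distance about $2^{-j}$ from $A$, $H$ is a conditional expectation of a circle average of comparable radius, and the supremum of these averages has mean~$O(j)$. Summing over~$j$,
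\begin{equation}\label{e_exit}
\EE[|H(Y_\sigma)|;\ \sigma<\tau_\rho]\le C .
\end{equation}

For $x\in\rho\Z^2$ within $\rho$ of $U'$, define the $\F(D\setminus B_k)$-measurable weights
\[
Z_k(x)=\1\{A\text{ meets }B_k\}\,P_z[Y\text{ hits }B_k\text{ before }A^{-B_k}\text{ and before }\sigma].
\]
They increase with $k$. We take $k_*$ so that $B_{k_*}\Subset U$, and put $Z_k=1$ for $k>k_*$. Let $S_k=\sum_x\EE Z_k(x)$.

\begin{lem}\label{l_S}
We have $S_k\le C\exp(k^{17/4})$. For $k_0\le k\le k_*$,
\begin{equation}\label{e_wt}
\sum_x\EE\Big[Z_{k-3}(x);\ \inf_{\frac34B_k}h_k<-k^5\Big]\le Ce^{-k}.
\end{equation}
The same holds for $\sup h_k>k^5$ if we sum over the $x$ with $z\notin B_k(x)$. If $|\mu|\le\ln(1/\rho)$, then
\begin{equation}\label{e_mom}
\EE\big[(\Phi_{\rho/2}(Y_{\tau_\rho})-\mu)_-^2;\ \tau_\rho\le\sigma\big]\le C .
\end{equation}
The positive part obeys the same bound on $\{\dist(z,A)>d\}$, with $C$ depending on~$d$.
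\end{lem}

\begin{proof}
If $Z_{k-3}>0$, then $B_k$ has no white circuit. If also $z\notin B_k$, it has no black circuit, for this would belong to $A^{-B_{k-3}}$ and would stop~$Y$. The $x$ with $z\in B_k$ contribute at most $C4^k$ to $S_{k-3}$. For the others, Lemma~\ref{l_tail} bounds the contribution of the complement of $\mathcal G=\{|h_k|\le k^2\text{ on }\frac34B_k\}$.

Let $f\ge0$ be a bump supported in $B_k$ and equal to $2k^2$ on $\frac34B_k$. Define $Z^*\le Z_k$ like $Z_k$, but with $A$ in place of $A^{-B_k}$. Couple $\PP_{-f}$ and $\PP$ by~(M). If the lowered system has a white circuit of $B_k$, then its $Z^*$ is at least the original $Z_{k-3}$. So by~\eqref{e_circ},
\[
\EE[Z_{k-3};\mathcal G]\le\EE_{-f}Z^*+\epsilon(k,k^2)\EE Z_k .
\]
The density of $\PP_{-f}$ is independent of $Z_k$, and exceeds $e^{Ck^4}$ with $\PP_{-f}$-probability at most $e^{-k^4}$. Moreover $\sum_xZ^*(x)\le C4^k$ by~(E). Altogether,
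\[
S_{k-3}\le e^{Ck^4}+C\sum_{i\ge k}\exp(-ck^{7/2}2^{i-k})S_{i+1}.
\]
For $k\ge k_*-3$ we have $S_k\le C\rho^{-2}\le C4^k$. Thus $s=\sup_kS_k\exp(-k^{17/4})$ is finite. If $k_0$ is large, the last display and the monotonicity of $S_k$ give $s\le C+s/2$.

Now~\eqref{e_wt} is Lemma~\ref{l_tail} with $t=k^5$. For~\eqref{e_mom}, note that $P_z[\tau_\rho\le\sigma,\,Y_{\tau_\rho}\in B(x,\rho)]\le Z_2(x)$. On $B(x,\rho)$, the function $\Phi_{\rho/2}-\mu-h_k$ is independent of $Z_k$, and its supremum norm exceeds $k^5$ with probability at most $Ce^{-ck^9}$. So the event $\Phi_{\rho/2}(Y_{\tau_\rho})-\mu<-2k^5$, $\tau_\rho\le\sigma$, has probability at most $Ce^{-k}$. For $k>k_*$ this is a direct Gaussian bound. The positive part is treated in the same way, with the direct bound once $2^k\rho>d/2$.
\end{proof}

\begin{prop}\label{p_robust}
There is an absolute constant $R_0$, and for every $W$ a constant $W'$, with the following property. If $[\mu-W,\mu+W]$ is a window at scale $\rho$, then $[\mu-W',\mu+W']$ is a window at every scale $R\rho$, $R\ge R_0$, even with $\eta_0/2$ in place of $\eta_0$.
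\end{prop}

\begin{proof}
When $R$ is bounded in terms of $W$, use~\eqref{e_P}. Otherwise rescale the larger disc to $D$, and recentre so that $\mu=W'\le\ln(1/\rho)$. We must show that a white circuit is likely under~$\PP$. Take $U=\frac12D$, $U''=\frac13D$, $U'=\frac25D$ and $z=0$. Optional stopping for $H(Y)$, with~\eqref{e_exit} and~\eqref{e_mom}, gives
\[
0=\EE\,\Phi_{\rho/2}(Y_{\tau_\rho\wedge\sigma})\ge W'\,\PP[\tau_\rho\le\sigma]-C .
\]
If there is no white circuit, $A$ reaches $\frac14D$, and then $\tau_\rho\le\sigma$ with conditional probability at least~$c$. So this happens with probability at most $C/W'$. The other colour is symmetric.
\end{proof}

\subsection{Pivotal discs}

Call a system \emph{regular} if $r=0$ and one interval $[-W,W]$ is a window at all small scales. In a regular system, boundedly many small discs are pivotal for any monotone quantity. This is a form of Russo's formula.

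Fix $B_4=B_4(x)\Subset U$. Let $G\ge0$ be a decreasing function of a closed set, which may also depend on $\F(D\setminus B_4)$. Assume that $G(A)$ is unchanged by repainting the inside of a black circuit lying in~$B_4$. Assume that $G(A^{-B_4})\le Z_4$, for some nondecreasing weights $Z_i$ as in Lemma~\ref{l_tail}. Put $\Delta(B)=G(A^{-B})-G(A^{+B})$.

\begin{lem}\label{l_piv}
In a regular system, for $2^js\le\rho$,
\[
N_j:=\sum_{y\in s\Z^2\cap B(x,5\rho)}\EE\,\Delta(B(y,2^js))\le C4^j\mathcal Z,\qquad\mathcal Z=\sum_{i\ge4}e^{-c2^i}\EE Z_i .
\]
\end{lem}

\begin{proof}
Fix a large constant $k$. If $2^{j+k}s>\rho$, the bound is trivial. Otherwise let $B=B(y,2^js)$ and $B'=2^kB$. A circuit of $B'$ of either colour forces $\Delta(B)=0$. Apply Lemma~\ref{l_tail} with $t=k^5$ and the weights $\Delta(2^iB)$, replacing them by the $Z_i$ once the radius exceeds~$\rho$. This controls the event that $|h_{B'}|>k^5$ somewhere in $\frac34B'$.

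On the complementary event, condition on $\F(D\setminus B')$. Let $f_y\ge0$ be a bump supported in $B'$ and equal to $2k^5$ on $\frac34B'$. Under $\PP_{-f_y}$ a white circuit is likely, and it gives $G(A)=G(A^{-B})$. Under $\PP_{f_y}$ a black circuit is likely, and it gives $G(A)=G(A^{+B})$. So by~(M), conditionally,
\[
\EE\Delta(B)\le\EE_{-f_y}G(A)-\EE_{f_y}G(A)+2\epsilon(k,k^5)\Delta(B').
\]
Let $\zeta=(\Phi,f_y)_\nabla/\|f_y\|_\nabla$, and let $\varphi(\zeta)$ be the conditional mean of $G(A)$ given also~$\zeta$. By~(M), $\varphi$ is nonincreasing, with total variation at most $\Delta(B')$. We have
\[
\EE_{-f_y}G-\EE_{f_y}G=\int\PP\big[|\zeta-v|\le\|f_y\|_\nabla\big]\,|d\varphi(v)|,\qquad
-\EE[\zeta G]=\int\frac{e^{-v^2/2}}{\sqrt{2\pi}}\,|d\varphi(v)| .
\]
Truncating at a large $|v|$, the first quantity is at most $C_k$ times the second, plus $\epsilon(k,k^5)\Delta(B')$.

Take for $f_y$ the translates of a mollified indicator of a union of grid squares, so that they sum to a constant of order~$4^j$. Let $\chi\ge\1_{B(x,5\rho)}$ be a smooth cutoff at scale $\rho$, supported in $B(x,7\rho)$. Then $F=\sum_y\chi(y)f_y$ is supported in $B_4$, and $\|F\|_\nabla\le C_k4^j$. Each term $-\EE[G(A)(\Phi,f_y)_\nabla]$ is conditionally nonnegative. So their sum is at most $\EE[Z_4|(\Phi,F)_\nabla|]\le C_k4^j\EE Z_4$. We arrive at
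\[
N_j\le C_k4^j\mathcal Z+\sum_{i\ge k,\ 2^{j+i}s\le\rho}\epsilon_iN_{j+i},\qquad\text{with }\sum_{i\ge k}4^i\epsilon_i\le\tfrac12
\]
if $k$ is large. Take the maximum of $4^{-j}N_j$.
\end{proof}

\section{Proofs of the main results}

\subsection{The boundary value is deterministic}

In a regular system, \eqref{e_exit} and~\eqref{e_mom} hold at all scales. Given $A$, the martingale $H(Y_{\tau_\rho\wedge\sigma})$ thus has negative part bounded in~$L^1$. Hence $\beta=\lim_{t\uparrow\tau}H(Y_t)$ exists a.s.\ on $\{0<\tau<\sigma\}$.

\begin{prop}\label{p_b}
For every regular system there is a constant $b$ such that $\beta=b$ a.s.\ on $\{0<\tau<\sigma\}$, for all choices of $U,U',U''$ and $z$. On the event that the component of $D\setminus A$ containing $z$ has closure in $U$, we have $H(z)=b$.
\end{prop}

\begin{proof}
The second assertion follows from the first, since by Lemma~\ref{l_S} the martingale is bounded in $L^2$ on that event.

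Suppose the first fails. Then there are $q\in\R$, $\zeta>0$, and two choices of the discs and of $z$, possibly the same, such that $\beta>q+3\zeta$ has positive probability for one and $\beta<q-3\zeta$ has positive probability for the other. We may assume that on these events $Y_\tau$ lies in a compact set $U_0\subset U''$.

We shall attach to $A$ a small standard gadget, which carries its own boundary value~$L^*$. We describe the construction for the first choice, but take all constants suitable for both. The constants $p_0,p_1,\dots>0$ will not depend on the parameter $\theta>0$ of Step~1, nor on~$\rho$, which is small depending on~$\theta$.

\smallskip\emph{Step 1: reading $\beta$ at a macroscopic scale.}
Let $\hat A$ consist of the $\delta$-squares met by $A$ and their neighbours. It is local, and its harmonic function $\hat H$ tends to $H$ as $\delta\to0$. Let $\hat\tau$ be the first time $Y$ is within $\delta'$ of $\hat A$, and let
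\[
F=\{0<\hat\tau<\sigma,\ \hat H(Y_{\hat\tau})>q+2\zeta\},\qquad
\Omega=F\cap\Big\{\tau<\sigma,\ \inf_{\hat\tau\le t<\tau}H(Y_t)<q+\zeta\Big\}.
\]
Choosing $\delta'$ and then $\delta$ small, we have
\begin{equation}\label{e_Om}
\PP[F,\ \tau<\sigma,\ Y_\tau\in U_0]\ge p_0,\qquad\PP[\Omega]\le\theta .
\end{equation}

From now on $x$ ranges over the points of $\rho\Z^2$ near $U_0$ with $|x-z|\ge\delta'/2$. Let $\mathcal N_x$ be the event that $A$ meets $B_4(x)$ and that $\hat A$ is the same for all repaintings of $B_4(x)$. For a closed set $K$ put
\[
G_x(K)=\1_{\mathcal N_x}P_z\big[F,\ Y\text{ hits the segment }[x,x+\rho]\text{ before }K\text{ and before }\sigma\big].
\]
On $\mathcal N_x$, the event $F$ is determined by $Y$ and $\F(D\setminus B_4)$. So $G_x$ is of the kind considered in Lemma~\ref{l_piv}, with the weights $Z_i(x)$.

Apply Lemma~\ref{l_piv} at a macroscopic scale to the number of $\delta$-squares \emph{not} met by~$A$. It shows that the expected number of $x$ for which repainting $B_4(x)$ can change $\hat A$ is at most~$C_\delta$. By Beurling's estimate, each such $x$ has weight $O(\sqrt{\rho/\delta'})$. Stopping $Y$ at $\tau_{3\rho}$, we deduce from~\eqref{e_Om} that
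\begin{equation}\label{e_p1}
\sum_x\EE[G_x(A);\ 2\rho\le\dist(x,A)\le4\rho]\ge p_1 .
\end{equation}

\emph{Step 2: a tube from $x$ to $A$.}
Let $s=\eta\rho$, with $1/\eta$ a large multiple of $1000$. Until the end of Step~4 we use $s$ as the unit of length and $x$ as the origin.

Suppose that $2\rho\le\dist(x,A)\le4\rho$. Consider self-avoiding paths on $1000\Z^2$ in $B(x,5\rho)$ which begin with $[x,x+\rho]$, keep a distance more than $100$ from $A$, and end at a point $y$ within $1100$ of~$A$. There are at least $c/\eta$ possible endpoints~$y$. Indeed, take the concentric lattice squares, of half-sides between $\rho/4$ and $\rho/2$, around the point of $A$ nearest to~$x$. The boundary of each meets $A$, and also passes well inside $B(x,\dist(x,A))$, so it contains such a~$y$.

By Lemmas~\ref{l_piv} and~\ref{l_S}, $\sum_x\sum_y\EE\Delta(B(y,2^{12}))\le C$, where $\Delta$ refers to~$G_x$. Fix $\eta$ small. Then on at least half of the mass in~\eqref{e_p1}, some endpoint satisfies $G_x(A^{+B(y,2^{12})})\ge\frac12G_x(A)$. There are finitely many shapes of paths, so one shape accounts for a positive fraction of this mass. Fix it.

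Let $Q$ be the square of half-side $2500$ centred at~$y$, and $Q'$ its $10$-neighbourhood. Let $\gamma$ be the path stopped on reaching $Q$, and $N_a$ the $a$-neighbourhood of~$\gamma$. Let $\mathcal I$ be the event that a black path avoiding $N_{100}$ joins the source to $B(y,1200)$. Let $K_\gamma$ consist of the source, of $Q'$, and of the black paths from them that avoid $N_{50}$. On $\mathcal I$ we have $K_\gamma\subset A^{+B(y,2^{12})}$. Thus $J_x=\1_{\mathcal I}G_x(K_\gamma)$ satisfies
\begin{equation}\label{e_p2}
\textstyle\sum_x\EE J_x\ge p_2,\qquad J_x\le Z_4(x).
\end{equation}

\emph{Step 3: the change of measure.}
Let $f=f^+-f^-$, where $f^\pm\ge0$ are smooth. The function $f^-$ equals $\lambda$ on $N_{90}$ and vanishes off $N_{99}$. The function $f^+$ equals $2\lambda$ within distance $1$ of $\gamma\cup Q$, and vanishes beyond distance~$2$. So $f$ builds a black core inside a white sleeve.

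To isolate the tip of the core we add a \emph{door}. Let $k$ be large, and $D_j=B(20,5+j2^{-7k})$ for $0\le j\le2^{7k}$. Let $f_j\ge0$ be supported in $D_{j+1}\setminus D_j$, at most $2k^2$, and equal to $2k^2$ on the middle half of this annulus. Put $\mathbf Q=\PP_{f+f_j}$; the index $j$ is chosen below.

Lowering by $f^-$ leaves $\mathcal I$ unchanged and increases $G_x(K_\gamma)$. Raising by $f^++f_j$ leaves $K_\gamma$ unchanged and favours~$\mathcal I$. So by~(M), \eqref{e_p2} also holds under~$\mathbf Q$.

We measure the size of a family of events $(E_x)$ by $\sum_x\EE_{\mathbf Q}[Z_4(x);E_x]$. The tilt does not affect $\F(D\setminus B_4)$. By Lemma~\ref{l_S}, for fixed large $m$, the size is at most $Ce^{-m}+C_m\epsilon$ provided that $E_x$ has conditional probability at most $\epsilon$, given $\F(D\setminus B_m)$, whenever $|h_m|\le m^5$ on $\frac34B_m$.

Consider the following events.
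\begin{itemize}
\item[(a)] No white path of diameter $1/100$ lies within distance $1/2$ of $\gamma\cup Q$. No black path of diameter $1/100$ lies in $N_{80}\setminus D_{j+1}$ at distance at least $3$ from $\gamma\cup Q$.
\item[(b)] There is a black circuit in $D_{j+1}\setminus D_j$ around $D_j$.
\end{itemize}
Cover the regions involved by small discs and use~\eqref{e_P}. The size of the complement of (a) tends to $0$ as $\lambda\to\infty$, uniformly in $k$ and $j$. For fixed $\lambda$, the size of the complement of (b) tends to $0$ as $k\to\infty$. Both statements are uniform in~$\rho$.

Let $K_j$ be the set of points of $\overline B(0,12)$ joined to $D_j$ by a black path in $B(0,30)$. On $\mathcal I$, (a) and~(b), the core and the circuit belong to $A$, and every black path from the source to the tip passes through $D_{j+1}$. Hence
\begin{equation}\label{e_sand}
K_j\subset A\cap\overline B(0,12)\subset K_{j+1}.
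\end{equation}

\emph{Step 4: the boundary value of the gadget.}
Let $\Lambda=B(0,45)$. The restriction of $f$ to $\Lambda$ does not depend on the shape of~$\gamma$. Let $\mathbf M$ be the law in $\Lambda$ of a zero-boundary GFF plus $f$, with kernel~$\kappa$. Let $\hat K_j$ be the union of the squares of side $2^{-3k}$ met by~$K_j$. These sets increase, and have at most $C2^{6k}$ squares. So we can choose $j$ with $\mathbf M[\hat K_j\ne\hat K_{j+1}]\le C2^{-k}$. Adding $f_j$ increases $K_j$ and does not change $K_{j+1}$, so the bound persists.

Let $y_0=-5$, let $y_*$ be a point of $\hat K_{j+1}$ nearest to $y_0$, and let $d=|y_0-y_*|$. On (a) and (b) we have $1\le d\le6$. Put $y_i=y_*+2^{-i}(y_0-y_*)$ and
\[
L^*=\frac1k\sum_{i=k+1}^{2k}\Phi_{2^{-i-1}d}(y_i),
\]
with $L^*=0$ if $d\notin[1,6]$. The law of $L^*$ is not affected by $f_j$. Under $\mathbf M$, one of the events $L^*\le q$ and $L^*\ge q$ has probability at least~$1/2$. Since $\mathbf M$ is common to our two choices, and the argument for the second is identical with inequalities reversed, we may assume that it is the former.

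The variable $J_x$ is $\F(D\setminus\Lambda)$-measurable. Given this $\sigma$-field, the law under $\mathbf Q$ inside $\Lambda$ is $\mathbf M$ shifted by $f_j$ and by a harmonic function. The law of this function, jointly with $Z_4$, does not depend on $\lambda$ or $k$. So for some constant $M$, it is bounded by $M$ on $B(0,40)$ outside events of size $p_2/2$. By the Cameron--Martin theorem,
\[
\textstyle\sum_x\EE_{\mathbf Q}[J_x;\ L^*\le q]\ge p_3,
\]
with $p_3$ independent of $\lambda$ and $k$. For the same reason, the size of $\{\hat K_j\ne\hat K_{j+1}\}$ tends to $0$ as $k\to\infty$.

When \eqref{e_sand} holds and $\hat K_j=\hat K_{j+1}$, the circles defining $L^*$ are determined by $\F_A$. They avoid $A$, and their distances to $A$ are comparable to their radii. Given $\F_A$, under $\mathbf Q$, the corresponding average minus $\frac1k\sum H(y_i)$ is Gaussian. By Beurling's estimate, its terms have covariances at most $C2^{-|i-i'|/2}$, so its variance is $O(1/k)$. Its mean is the average of the values $(f+f_j)(y_i)-E_{y_i}(f+f_j)(Y_\tau)$, which is $O((\lambda+k^2)2^{-k/2})$. Also $Z_4$ is $\F_A$-measurable.

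Now fix $\lambda$, and then $k$, large. We obtain
\begin{equation}\label{e_p3}
\sum_x\EE_{\mathbf Q}\Big[J_x;\ \text{(a), (b)},\ B(y_0,d)\cap A=\varnothing,\ \min_iH(y_i)\le q+\zeta/2\Big]\ge p_3/2 .
\end{equation}

On this event $A\subset K_\gamma\cup N_{10}$, and $A$ avoids $N_{70}\setminus(N_{10}\cup Q')$. So a path $Y$ counted in $J_x$ reaches the arc $\partial N_{40}\setminus Q'$ before~$A$. From there it can follow the sleeve to $y_0$ and enter $B(y_0,d)$. By the minimum principle, the set $\{H\le q+\zeta/2\}$ joins some $y_i$ to the circle around it. So $Y$ can hit this set, and then hit $A$ before $\sigma$. All this has probability at least $c(\eta,k)$.

\emph{Step 5: the contradiction.}
Let $\Omega_x$ be the event that $\Omega$ occurs, $A$ meets $B_4(x)$, and $Y$ visits $B_4(x)$ before $\tau$. We have shown that $\sum_x\mathbf Q[\Omega_x]\ge p_4$. The norm $\|f+f_j\|_\nabla$ is bounded in terms of $\eta,\lambda,k$. The density of $\mathbf Q$ is independent of $Z_4(x)$, and $P_z[\Omega_x]\le Z_4(x)$. Truncating the density, we get $\sum_x\PP[\Omega_x]\ge p_5$. But by (E), \eqref{e_Om} and Cauchy--Schwarz, this sum is at most $C\sqrt\theta$. This is absurd for small~$\theta$.
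\end{proof}

\subsection{Identification of the limit}

Recentring by $t$ replaces $b$ by $b-t$. Let $A_\delta$ be the cluster of the source $\{1-\delta\le|x|\le1\}$, and let $A_0=\bigcap_\delta A_\delta$. This is a connected local set containing $\partial D$.

\begin{prop}\label{p_fps}
In a regular system with $b<0$, a.s.\ $A_0=\FPS_b$.
\end{prop}

\begin{proof}
We first show that the harmonic function $H$ of $A_0$ equals $b$. Choose $f\ge0$ supported in the collar of width $\delta$, and so large that under $\PP_f$, with probability $1-\delta$, the cluster $A^\delta$ of the collar of width $\delta/2$ contains a circuit in $\{1-\delta<|x|<1-2\delta/3\}$. We work on this event. In the coupling~(M), $A_{\delta/2}\subset A^\delta\subset A_\delta$, and $A^\delta$ is local for the unshifted field. By Proposition~\ref{p_b}, its harmonic function in $B(0,1-\delta)$ is $b-N$, where $N(y)=E_yf(Y_\tau)\ge0$. We set $N=0$ on $A^\delta$.

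We claim that $\EE N(y)^4\le C$ whenever $2d:=1-|y|\ge4\delta$. Let $y'$ maximize $(d-|y-y'|)N(y')$, and put $d'=(d-|y-y'|)/2$. Then $N\le2N(y')$ on $B(y',d')$, and $N(y')\ge N(y)d/2d'$. If $N(y')>0$, Beurling's estimate shows that $A^\delta$ avoids $B(y',cd')$. By Harnack's inequality, for some $j\ge0$ one of $C4^j$ fixed discs of radius $c2^{-j}d$ avoids $A^\delta$ and has $N\ge c2^jN(y)$ at its centre. There $b-N$ is the conditional mean of a circle average of variance $O(j+1)$. So $\EE N(y)^4\le C\sum_j16^{-j}4^j(j+1)^2$, as claimed.

Let $\delta\to0$. Given $A_0$, the field off $A_0$ is then a zero-boundary GFF plus a harmonic function at most~$b$. Hence $H\le b<0$.

Fix $\xi\in\partial D$. The averages of $\Phi$ on the circles $\partial B((1-2^{-j})\xi,2^{-j-1})$ have Ces\`aro means tending to $0$ in $L^2$. When such a disc avoids $A_0$, the conditional mean of its average is at most~$b$. So a.s.\ infinitely many of the discs meet~$A_0$. As $A_0$ is connected to $\partial D$, Brownian motion conditioned to exit at $\xi$ hits $A_0\cap D$ a.s. Thus $Y$ hits $A_0$ before $\partial D$.

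Let $\sigma'$ be the exit time of $B(0,1-\delta')$, with $\delta'\ge4\delta$. Then
\[
N(z)\le E_z[N(Y_{\sigma'})^2]^{1/2}\,P_z[Y\text{ avoids }A_0\text{ up to }\sigma']^{1/2}.
\]
The first factor is tight, and the second tends to $0$ with $\delta'$. So $N\to0$ in probability as $\delta\to0$, and $H\equiv b$.

It remains to check positivity. If $A_0$ meets $B(y,\rho)$, no white circuit surrounds this disc. Lemma~\ref{l_tail}, with all weights equal to $1$, gives
\[
\PP[A_0\text{ meets }B(y,\rho),\ \Phi_\rho(y)<-2k^5]\le Ce^{-k},
\]
locally uniformly in $y$. The events $\{\Phi_\rho(y)<-2k^5\}$ have probability tending to $1/2$ as $\rho\to0$, and are asymptotically independent of any fixed event. Hence $\PP[y\in A_0]=0$. Since $\EE[\Phi_\rho(y)\mid\F_{A_0}]=b$ when the disc avoids $A_0$, the negative part of $\EE[\Phi_\rho(y)\mid\F_{A_0}]-b$ tends to $0$ in $L^1$. So $\EE[\Phi\mid\F_{A_0}]-b$ is a nonnegative measure, and the uniqueness theorem of~\cite{ALS1} applies.
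\end{proof}

\begin{lem}\label{l_rect}
For all but countably many $\theta$ there is a $\{0,1\}$-valued functional $\mathcal C_R$, $R=R_\theta$, such that in every regular system the indicator of a black crossing of $R$ is a.s.\ $\mathcal C_R(\Phi-b)$. Moreover, there is an absolute constant $W_0$ such that $[b-W_0,b+W_0]$ is a window at scale $1$ in every regular system, even with $\eta_0/2$ in place of $\eta_0$.
\end{lem}

We say that $\varphi$ has a \emph{first passage crossing} of $R$ if $\mathcal C_R(\varphi)=1$, and put $T_R(\varphi)=\operatorname{ess\,inf}\{t:\mathcal C_R(\varphi+t)=1\}$. The proof expresses $\mathcal C_R$ through first passage sets.

\begin{proof}
By recentring and absolute continuity we may assume $b=-1$. Let $R'$ be a rectangle which is thinner than $R$ and protrudes from it at both ends. Choose $f=f^+-f^-$ as follows. The function $f^-$ vanishes near $R'$. It is large along a wall which follows the two long sides of $R$ and closes up beyond the right end of~$R'$. The function $f^+$ vanishes near $R$ and near the wall. It is large along a circle close to $\partial D$, and along a path from this circle which crosses $R'$ to the left of~$R$. Let $E_f$ be the event that $\FPS_{-1}(\Phi+f)$ enters the region inside the wall and to the right of~$R$.

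Couple $\PP$ with $\PP_f$ by applying (M) twice. By Proposition~\ref{p_fps}, $E_f$ is an event about the boundary cluster of the shifted system. By~\eqref{e_P}, with high probability the wall blocks black paths and the raised set carries connected black paths. The boundary cluster meets the circle with high probability if the latter is close to $\partial D$. So, up to arbitrarily small probabilities,
\[
\{R'\text{ is crossed}\}\subset E_f\subset\{R\text{ is crossed}\}.
\]
The event $E_f$ depends on $\Phi$ alone, and one $f$ serves any two systems. Hence, if two regular systems are coupled with the same field, a crossing of $R'$ in one a.s.\ implies a crossing of $R$ in the other.

Fix one regular system as a reference. Its crossing probability of $R_\theta$ is monotone in~$\theta$. At a point of continuity, the crossing events of any two systems, taken conditionally independent given $\Phi$, coincide. This gives $\mathcal C_R$.

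A black circuit of $D$ is implied by crossings of four fixed rectangles. The absence of a white circuit implies a black crossing of one of four such rectangles in the short direction. In the reference system these probabilities tend to $1$, respectively $0$, as the level tends to $+\infty$, respectively $-\infty$, by~\eqref{e_P}. The comparison above transfers these bounds to all regular systems.
\end{proof}

\subsection{Proofs of Theorems~\ref{t_disc} and~\ref{t_torus}, and of Proposition~\ref{p_ex}}

\begin{proof}[Proof of Theorem~\ref{t_disc}]
Let $\rho_j=R_0^{j-J}$ for $0\le j\le J=J_n$, where $1000r_n\le\rho_0<1000R_0r_n$. For the $n$th rule, call a height $x$ \emph{good at scale $j$} if the cloud in $B(0,\rho_j)$ has a black circuit at height $x+W$, and a white circuit at height $x-W$, each with probability at least $1-\eta_0$.

By admissibility, (L), (M) and a union bound over cells, there is $W_1$ such that any limit at scale $\rho_0$, centred at $m_n$, has the window $[-W_1,W_1]$, with $\eta_0/2$. Fix $W$ larger than $W_0$, $W_1$ and the constant $W'(W_1)$ of Proposition~\ref{p_robust}.

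\emph{Claim.} For every small $\epsilon>0$ and all large $n$, there is for each $j\le J$ a height $x_j$ which is good at scale~$j$ and satisfies $|x_j-m_n|\le\epsilon j$.

Suppose not, and let $j=j_n$ be the first index at which this fails, along a subsequence. Rescale $B(0,\rho_j)$ to~$D$. If $j_n$ stays bounded, take a limit centred at $m_n$. Proposition~\ref{p_robust} shows that $m_n$ is good at scale $j$ for large~$n$, a contradiction.

So let $j_n\to\infty$. As $m_n\ge cJ$, all the heights $x_i$, $i<j$, tend to infinity when $\epsilon$ is small. Fix $i\ge2$ and take a limit centred at $x_{j-i}$. By Proposition~\ref{p_robust}, it has the window $[-W'(W),W'(W)]$ at the scales $\rho_{j-1}$ and~$\rho_j$. Two windows at the same scale are close, so $|x_{j-i}-x_{j-1}|\le C_W$ for large $n$, with $C_W$ independent of~$i$. A limit centred at $x_{j-1}$ is therefore regular.

By Lemma~\ref{l_rect}, the height $x_j=x_{j-1}+b$ is good at scale $j$ for large $n$. Comparing windows at scale $\rho_j$ gives $|x_j-x_{j-i}|\le C_W$ for each fixed $i\ge2$ and large~$n$. With $i\ge C_W/\epsilon$ we get $|x_j-m_n|\le\epsilon j$. This contradiction proves the claim.

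The same argument shows that every limit centred at $x_J$ is regular. Fix a non-exceptional rectangle~$R$. The function $t\mapsto\EE\,\mathcal C_R(\Phi+t)$ is nondecreasing, nonconstant, and analytic by the Cameron--Martin formula, so it is strictly increasing. Define $X_n^c$ as the height at which $R$ is crossed with probability $\EE\,\mathcal C_R(\Phi)$. Along any convergent subsequence, $X_n^c-x_J\to b$. Thus $X_n^c\sim m_n$, and every limit centred at $X_n^c+a$ is regular with $b=-a$.

By Proposition~\ref{p_fps}, every subsequential limit of $A_{n,\delta}$ contains $\FPS_{-a}$. Take such limits for a sequence $\delta_k\to0$, and approximate them along a diagonal sequence $n_k\to\infty$. The same proposition shows that any limit of $A_{n_k,\delta_k}$ is contained in $\FPS_{-a}$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_torus}]
Place $R$ inside a disc $V$ of the torus, with $V''$ embedded. Let $t_n(a)$ be the time at which the Brownian motion completes the mean number of pieces corresponding to height $X_n^c+a$. The endpoints of the pieces form a uniformly ergodic Markov chain, so the last part of Proposition~\ref{p_LM} applies at time $t_n(a)$.

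By the functional central limit theorem, jointly for finitely many $a$, we have $\sqrt{2\pi t_n(a)}-X_n^c\to a+\zeta$ for a single Gaussian variable~$\zeta$. The occupation field at $t_n(a)$, centred and normalized with height $X_n^c$, converges to $\Phi^{\mathbb T}+a+\zeta$. By Lemma~\ref{l_rect}, for a.e.\ $a$, the rectangle is crossed at time $t_n(a)$, in the limit, exactly when $a+\zeta>T_R(\Phi^{\mathbb T})$. Crossing is monotone in time, so it remains to let $a$ run over a fine grid.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p_ex}]
Part (ii) follows from Chebyshev's inequality and scaling.

For (i) we use the planar version of the tightness theorem of Belius, Rosen and Zeitouni~\cite{BRZ}. Let $\Theta_\eps$ be the time that planar Brownian motion spends in the unit disc until its $\eps$-sausage covers that disc. Then $\sqrt{2\Theta_\eps}-2\ln(1/\eps)+\frac12\ln\ln(1/\eps)$ is tight.

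Rescale the cell to unit size. It lies between two fixed discs, so it suffices to treat a disc, contained in $V\Subset V''\Subset B(0,2)$. Stop planar Brownian motion after the mean number of pieces corresponding to height $m_n+t$. Its occupation density in the disc is then $(m_n+t)^2/2\pi+O(m_n)$ in probability. So it covers the disc with high probability for large positive $t$, and with small probability for large negative~$t$.

For this path and for the cloud, $\M_n$ is tight in the supremum norm, because the densities $dp_e/dp$ are uniformly smooth. Raising the height by $t'$ adds a positive multiple of $t'\bar p$ to $\M_n$. So for large $t'$, with high probability, the measure $p_{\mathbf e}$ of the path lies between those of the clouds at heights $m_n+t\pm t'$. The second part of Lemma~\ref{l_pieces} transfers the two bounds to the cloud. Finally, $r_n\ge\eps_n^\varkappa$ gives $m_n\ge c\ln(1/r_n)$.
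\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{AB} Y.~Abe, M.~Biskup (2022) Exceptional points of two-dimensional random walks at multiples of the cover time. \emph{Probab. Theory Related Fields} \textbf{183}.
\bibitem{ALS1} J.~Aru, T.~Lupu, A.~Sep\'ulveda (2020) The first passage sets of the 2D Gaussian free field. \emph{Probab. Theory Related Fields} \textbf{176}.
\bibitem{ALS2} J.~Aru, T.~Lupu, A.~Sep\'ulveda (2020) The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. \emph{Comm. Math. Phys.} \textbf{375}.
\bibitem{BRZ} D.~Belius, J.~Rosen, O.~Zeitouni (2020) Tightness for the cover time of the two dimensional sphere. \emph{Probab. Theory Related Fields} \textbf{176}.
\bibitem{BGP} D.~de Bernardini, C.~Gallesco, S.~Popov (2018) On uniform closeness of local times of Markov chains and i.i.d.\ sequences. \emph{Stochastic Process. Appl.} \textbf{128}.
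\bibitem{CP} F.~Comets, S.~Popov (2018) Two-dimensional Brownian random interlacements. arXiv:1804.05967.
\bibitem{CPV} F.~Comets, S.~Popov, M.~Vachkovskaia (2016) Two-dimensional random interlacements and late points for random walks. \emph{Comm. Math. Phys.} \textbf{343}.
\bibitem{DPRZ} A.~Dembo, Y.~Peres, J.~Rosen, O.~Zeitouni (2006) Late points for random walks in two dimensions. \emph{Ann. Probab.} \textbf{34}.
\bibitem{DRZ} A.~Dembo, J.~Rosen, O.~Zeitouni (2026) Limit law for Brownian cover time of the two dimensional torus. arXiv:2610.03555.
\bibitem{DL} J.~Ding, L.~Li (2018) Chemical distances for percolation of planar Gaussian free fields and critical random walk loop soups. \emph{Comm. Math. Phys.} \textbf{360}.
\bibitem{DWW} J.~Ding, M.~Wirth, H.~Wu (2022) Crossing estimates from metric graph and discrete GFF. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{58}.
\bibitem{DGRST} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez, F.~Severo, A.~Teixeira (2023) Phase transition for the vacant set of random walk and random interlacements. arXiv:2308.07919.
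\bibitem{GNQ} Y.~Gao, P.~Nolin, W.~Qian (2024) Percolation of discrete GFF in dimension two, I and II. Preprints.
\bibitem{LP} G.~Last, M.~Penrose (2017) \emph{Lectures on the Poisson Process}. Cambridge University Press.
\bibitem{LG} J.-F.~Le Gall (1992) Some properties of planar Brownian motion. \emph{Lecture Notes in Math.} \textbf{1527}.
\bibitem{LS} O.~Louidor, S.~Saglietti (2026) A limit in law for the cover time and last visited vertex of wired planar domains. arXiv:2602.21277.
\bibitem{Mi} J.~Miller (2010) Universality for SLE(4). arXiv:1010.1356.
\bibitem{SS1} O.~Schramm, S.~Sheffield (2009) Contour lines of the two-dimensional discrete Gaussian free field. \emph{Acta Math.} \textbf{202}.
\bibitem{SS2} O.~Schramm, S.~Sheffield (2013) A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} \textbf{157}.
\bibitem{Sz} A.-S.~Sznitman (2010) Vacant set of random interlacements and percolation. \emph{Ann. of Math.} \textbf{171}.
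\bibitem{We} W.~Werner (2016) On the spatial Markov property of soups of unoriented and oriented loops. \emph{S\'eminaire de Probabilit\'es} XLVIII.
\bibitem{Zh} Y.~Zhou (2026) A limit law for the cover time of the two-dimensional discrete torus. arXiv:2610.01852.
\end{thebibliography}}
\end{document}
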